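\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ma}{\mathbb{M}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\widetilde}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\nn}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cs}{{\rm C}$^\ast$}
\newcommand{\step}[1]{\par\medskip\noindent{\sc #1}\par\smallskip\noindent}
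\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Stability of representations and order zero maps]{Stability of representations and order zero maps of arbitrary C$^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a bounded linear map from an arbitrary \cs-algebra into the operators on a Hilbert space, or into any injective von Neumann algebra, which is multiplicative and self-adjoint up to $\e$ lies within $K\e$ of a $^\ast$-homomorphism, where $K$ is an absolute constant. The same holds for Jordan $^\ast$-homomorphisms, and every self-adjoint $\e$-order zero map lies within $K\sqrt{\e}$ of a disjointness preserving map. Both orders of approximation are optimal. Neither nuclearity nor complete boundedness is assumed.
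\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent
Linear maps between \cs-algebras which preserve orthogonality are very rigid. By a theorem of Wolff \cite{wolff}, a bounded self-adjoint map of this kind on a unital algebra is a Jordan $^\ast$-homomorphism multiplied by a commuting weight. In the completely positive case these are the order zero maps of Winter and Zacharias \cite{WZ}. This paper concerns the corresponding problem of Ulam: must a map which almost preserves orthogonality, or almost preserves products, be close to one which does so exactly?

\begin{definition}
Let $\phi\colon\Aa\to\Bb$ be a bounded linear map between \cs-algebras and let $\e\geq0$. The map $\phi$ is called
\begin{itemize}
\item $\e$-{\it self-adjoint} if $\n{\phi(x^\ast)-\phi(x)^\ast}\leq\e\n{x}$ for all $x$;
\item $\e$-{\it order zero} if $\n{\phi(x)\phi(y)}\leq\e\n{x}\n{y}$ for all $x,y\geq0$ with $xy=0$;
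\item $\e$-{\it disjointness preserving} if it has both properties above;
\item an $\e$-{\it Jordan $^\ast$-homomorphism} if it is $\e$-self-adjoint and $\n{\phi(x^2)-\phi(x)^2}\leq\e\n{x}^2$ for all $x$;
\item an $\e$-$^\ast$-{\it homomorphism} if it is $\e$-self-adjoint and $\n{\phi(xy)-\phi(x)\phi(y)}\leq\e\n{x}\n{y}$ for all $x,y$.
\end{itemize}
The prefix is dropped when $\e=0$.
\end{definition}

Approximately order zero maps were studied by Kochanek \cite{K}, following work on commutative algebras \cite{dolinar} and on surjective maps \cite{AEV}. Under additional hypotheses on $\phi(1)$, he showed that a self-adjoint $\e$-order zero map is close to a weighted \emph{approximate} Jordan $^\ast$-homomorphism. The stability of the latter maps was left open, and with it the stability of order zero maps.

For multiplicative maps, the positive results have been governed by amenability. Johnson \cite[Thm.~7.2]{johnson} proved that $\e$-$^\ast$-homomorphisms from a nuclear \cs-algebra into a von Neumann algebra are close to $^\ast$-homomorphisms. Nonlinear versions were obtained in \cite{MV} and \cite{AFT}, and then for all nuclear algebras by Roydor, who also proved the following converse.

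\begin{theorem}[{\cite[Thm.~A and \S3]{roydor}}]\label{T_roydor}
For every nonnuclear \cs-algebra $\Aa$ there are a semifinite factor $\NN$ and $\e_n$-$^\ast$-homomorphisms $\phi_n\colon\Aa\to\NN$ with $\e_n\to0$, whose distances from the set of $^\ast$-homomorphisms $\Aa\to\NN$ are bounded away from zero.
\end{theorem}

This leaves open the basic case of approximate representations, where the codomain is the algebra $\LL(\Hh)$ of all bounded operators on a Hilbert space. The analogy with groups suggests a negative answer. A countable group has stable unitary representations exactly when it is amenable, by \cite{kazhdan} and \cite{OAIulam} (see also \cite{BOT}). We show that for \cs-algebras the answer is always positive. Below, $K$ is an absolute constant.

\begin{theoremA}
Let $\Aa$ be any \cs-algebra and let $\NN$ be an injective von Neumann algebra, for instance $\NN=\LL(\Hh)$.
\begin{itemize}
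\item[{\rm (a)}] For every $\e$-$^\ast$-homomorphism $\phi\colon\Aa\to\NN$ there is a $^\ast$-homomorphism $\pi\colon\Aa\to\NN$ with $\n{\phi-\pi}\leq K\e$.
\item[{\rm (b)}] For every $\e$-Jordan $^\ast$-homomorphism $\phi\colon\Aa\to\NN$ there is a Jordan $^\ast$-homomorphism $J\colon\Aa\to\NN$ with $\n{\phi-J}\leq K\e$.
\end{itemize}
\end{theoremA}

\begin{theoremB}
Let $\Aa$ and $\NN$ be as above. For every self-adjoint $\e$-order zero map $\phi\colon\Aa\to\NN$ there is a disjointness preserving map $\Phi\colon\Aa\to\NN$ with $\n{\phi-\Phi}\leq K\sqrt{\e}$.
\end{theoremB}

By Theorem~\ref{T_roydor}, the assumption on $\NN$ in Theorem~A(a) cannot be omitted. The difficulty in both theorems is that the hypotheses give no control over the matrix amplifications of $\phi$. The next result removes this difficulty. Its constant $1$ for the completely bounded norm is essential for us, and the weight $\kappa$ is needed for Theorem~B.

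\begin{theoremC}
Let $\Aa$ be a \cs-algebra, let $\phi_1,\phi_2,\phi_3,\chi\colon\Aa\to\LL(\Hh)$ be bounded linear maps with $\n{\phi_i}\leq1$, and let $\kappa\in\LL(\Hh)$ be positive and invertible. Suppose that
\begin{equation}\label{triple}
\big\|\kappa\big(\phi_1(x)\phi_2(y)\phi_3(z)-\chi(xyz)\big)\kappa\big\|\leq\e\n{x}\n{y}\n{z}\qquad(x,y,z\in\Aa).
\end{equation}
Then there is a complete contraction $\Psi\colon\Aa\to\LL(\Hh)$ such that $\n{\kappa(\Psi(x)-\chi(x))\kappa}\leq3\e\n{x}$ for all $x\in\Aa$.
\end{theoremC}

We obtain $\Psi$ from averages of $\phi_1(a)\phi_2(a^\ast xb^\ast)\phi_3(b)$, where $a,b$ are long random words in free unitaries. Averaging of this type over amenable objects is classical (\cite{johnson}, \cite{kazhdan}, \cite{BOT}). For random walks on unitary groups of $\mathrm{II}_1$ factors see \cite{DP}; to our recollection, such walks are also used in \cite{OAIcoh}. Compressing a matrix of small support to a single element by a row and a column is an idea from the work of Christensen and Pisier on similarity problems (see \cite{pisier}).

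The closest precedent for Theorem~C is the recent solution of Kadison's similarity problem in \cite{OAIsim}, which treats exact derivations and homomorphisms. That proof also combines Popa's free independence theorem with elements of small trace, through a Hankel matrix estimate. For $\e=0$, Theorem~C implies the similarity theorem again, and we claim no novelty for this consequence. The new point is the decoupling in Sections 3 and 4. It applies to arbitrary bounded linear maps, so no multiplicative errors accumulate along the words.

\section{Preliminaries}
\noindent
We write $[n]=\{1,\dots,n\}$, and $\psi^{(n)}$ denotes the $n$-th matrix amplification of a map $\psi$. Inner products are linear in the first variable. A bounded linear map from $\Aa$ into a von Neumann algebra has a unique normal extension to $\Aa^{\ast\ast}$, with the same norm. Multilinear estimates such as \eqref{triple} pass to these extensions, one variable at a time, by Goldstine's theorem.

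We use the Stinespring and Wittstock dilation theorems and Arveson's commutant lifting (see \cite{paulsen}). We also use the standard properties of an injective von Neumann algebra $\NN\subseteq\LL(\Hh)$ (see \cite{blackadar}). It is the range of a conditional expectation on $\LL(\Hh)$. The commutant $\NN'$ and its normal images are injective. Finally, the weak$^\ast$ closed convex hull of the orbit of any operator under unitary conjugations from $\NN$ meets $\NN'$ (property~P). Two more results are needed.

\begin{theorem}[Christensen \cite{christensen}]\label{T_chr}
If $\Cc\subseteq\LL(\Kk)$ is a unital \cs-algebra and $T\in\LL(\Kk)$, then $2\,\mathrm{dist}(T,\Cc')$ equals the completely bounded norm of $\Cc\ni x\mapsto Tx-xT$.
\end{theorem}

\begin{theorem}[{Jacobson--Rickart \cite[Thm.~7]{JR}}]\label{T_JR}
Let $\theta$ be a Jordan homomorphism from $\Ma_n(D)$ into an associative ring, where $n\geq2$ and $D$ is a unital ring. Then the ring generated by the range of $\theta$ has a central idempotent $p$ such that $p\theta$ is multiplicative and $(\theta(1)-p)\theta$ is antimultiplicative.
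\end{theorem}

Now let $\QQ$ be a von Neumann algebra with a faithful normal tracial state $\tau$, center $\ZZ$ and center-valued trace $E$. A {\it coefficient algebra} is a \cs-subalgebra $\Bb\subseteq\QQ$ generated by $\ZZ$ and countably many elements. Given a countable family of unitaries $(u_l)$, a {\it word} is a product
$$
b_0u_{l_1}^{e_1}b_1\cdots u_{l_r}^{e_r}b_r\qquad(b_i\in\Bb,\ e_i=\pm1).
$$
It is {\it reduced} if $r\geq1$ and $E(b_i)=0$ whenever $l_i=l_{i+1}$ and $e_i=-e_{i+1}$. The family is {\it free over} $\Bb$ if $E$ vanishes on all reduced words.

By repeatedly splitting $b_i=E(b_i)+(b_i-E(b_i))$ and cancelling, we can write any word $t$ as an element $E_\Bb(t)\in\Bb$ plus a sum of reduced words. For a free family, $E_\Bb$ is the trace-preserving conditional expectation. The element $E_\Bb(t)$ depends only on the formal word $t$. It is zero if deleting the coefficients of $t$ leaves a nontrivial element of the free group. On matrices, $E$ and $E_\Bb$ act entrywise. The following facts are standard in free probability.

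\begin{lemma}\label{L_free}
Let $(u_l)$ be free over $\Bb$, let $u$ be one of its members, and let $\Bb_u$ be the \cs-algebra generated by $\Bb$ and the other members.
\begin{itemize}
\item[{\rm (a)}] The unitary $u$ is free over $\Bb_u$. The family remains free over $\Bb$ if $u$ is replaced by $vuv'$, with unitaries $v,v'\in\Bb_u$.
\item[{\rm (b)}] For square matrices $x,y$ over $\Bb$ of the same size,
$$
\n{xuy}\leq\n{E(x^\ast x)}^{1/2}\n{y}+\n{x}\n{E(yy^\ast)}^{1/2}.
$$
\item[{\rm (c)}] If $t_1,\dots,t_P$ are sums of reduced words in pairwise disjoint subfamilies, then $\n{\sum_pt_p}\leq2\sqrt{P}\max_p\n{t_p}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) If the other members are free over $\Bb$, then $\Bb_u\cap\ker E$ is the closed span of $\Bb\cap\ker E$ and the reduced words in those members. Hence the whole family is free over $\Bb$ if and only if the other members are free over $\Bb$ and $u$ is free over $\Bb_u$. The last condition is unchanged when $u$ is replaced by $vuv'$, since $E$ is tracial.

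For (b) and (c) we work in the $L^2$-space of the algebra generated by $\Bb$ and the family.

(b) Let $e_\pm$ project onto the closed span of the reduced words which begin with $u^{\pm1}$ and have $b_0=1$. Then $u=e_+u(1-e_-)+ue_-$, and $e_\pm be_\pm=E(b)e_\pm$ for $b\in\Bb$. Thus $\n{xe_+}^2\leq\n{E(x^\ast x)}$ and $\n{e_-y}^2\leq\n{E(yy^\ast)}$, which gives the claim.

(c) Let $e_p$ project onto the closed span of the reduced words whose first letter belongs to the $p$-th subfamily. These projections are mutually orthogonal, and $t_p=e_pt_p(1-e_p)+t_pe_p$. Each of the two resulting sums has norm at most $\sqrt{P}\max_p\n{t_p}$.
\end{proof}

\begin{theorem}[Popa \cite{popa}]\label{T_popa}
Let $\QQ=\MM^\omega$ be the tracial ultrapower of a type $\mathrm{II}_1$ von Neumann algebra $\MM$ with separable predual. Then over every coefficient algebra in $\QQ$ there is an infinite free family.
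\end{theorem}

To obtain this form, apply \cite[Thm.~0.1(a)]{popa} to the inclusion of $\MM$ in its free product with the hyperfinite $\mathrm{II}_1$ factor. That free product is a factor, and the relative commutant of $\MM$ in it is the center of $\MM$. No corner of $\MM$ embeds into this abelian algebra, so the cited theorem applies. It gives one Haar unitary which is free over the coefficient algebra. We then iterate, using the equivalence in the proof of Lemma~\ref{L_free}(a).

\section{Decoupling random words}
\noindent
In this section and the next, $\QQ$ is an ultrapower as in Theorem~\ref{T_popa}. Fix $N\in\mathbb N$, a finite set $I$ with $|I|>N$, and a nonempty finite set $S$ of unitaries of $\QQ$. Fix also a coefficient algebra $\Bb\supseteq S$ and a family $w_1,w_2,\dots$ free over $\Bb$. The construction depends on an integer $P$, and $o(1)$ refers to $P\to\infty$ with all other data fixed. Put
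$$
\mathcal P=\{(2N)^1,\dots,(2N)^P\},\qquad\Lambda=(2N)^{2P}.
$$

A {\it random letter} is $\zeta w_l$, with $\zeta$ uniform on the circle and $l$ uniform in $[\Lambda^3]$, independently. A {\it random separator} is a uniform element of $S$. A {\it random word of length} $q$ is a product $d_1s_1d_2\cdots s_{q-1}d_q$ of independent random letters $d_c$ and separators $s_c$. We will use only $\OO(P\Lambda)$ letters at a time. So with probability $1-o(1)$ their indices $l$ are distinct, and then the letters form a free family over $\Bb$.

Let $\mu_P$ be the law of a random word whose length is uniform in $[\Lambda]$. For a bounded trilinear form $F$ on $\QQ$, put
$$
F^\sharp(x)=\iint F(a,a^\ast xb^\ast,b)\,d\mu_P(a)\,d\mu_P(b)\qquad(x\in\QQ).
$$

Choose $p$ uniformly in $\mathcal P$. Given $p$, let $g_i$ $(i\in I)$ be independent random words of length $p$. Independently of these, let $h=sa$ and $h'=bs'$, where $a,b$ have law $\mu_P$, $s,s'$ are random separators, and all four are independent. A {\it monomial} is a word $g_{i_1}y_1g_{i_2}\cdots y_{r-1}g_{i_r}$ with $1\leq r\leq N$, distinct indices $i_c$, and $y_c\in\mathrm{span}\,S$. For formal words in the $g_i$, we compute $E_\Bb$ as for a free family.

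The idea of the next lemma is that a long random word carries almost no information about the block length $p$.

\begin{lemma}\label{L_mix}
Let $v,v'$ be monomials with no common index, and let $t$ be any word in the $g_i$ over $\Bb$. For every bounded trilinear form $F$ on $\QQ$,
\begin{equation}\label{mix}
\EE\,F(vh,\,h^\ast th'^\ast,\,h'v')=F^\sharp\big(E_\Bb(vtv')\big)+o(1).
\end{equation}
For every bounded bilinear form $G$ on $\QQ$,
\begin{equation}\label{mix1}
\begin{split}
\EE\,G(th'^\ast,h'v')&=\int G\big(E_\Bb(tv')b^\ast,b\big)\,d\mu_P(b)+o(1),\\
\EE\,G(vh,h^\ast t)&=\int G\big(a,a^\ast E_\Bb(vt)\big)\,d\mu_P(a)+o(1).
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
By linearity, we may assume that the coefficients of $v$ and $v'$ lie in $S$. Let $r$ and $r'$ be the numbers of indices in $v$ and $v'$. Take two independent infinite sequences of random letters and separators, and independent $\ell,\ell'$ uniform in $[\Lambda]$. Then
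$$
a=d_1s_1d_2\cdots s_{\ell-1}d_\ell,\qquad b=d'_{\ell'}s'_{\ell'-1}\cdots d'_2s'_1d'_1
$$
are independent with law $\mu_P$.

For each $p\in\mathcal P$ we define a tuple $g^{(p)}=(g_i^{(p)})_{i\in I}$. If $i$ is the $c$-th index of $v$, let $g_i^{(p)}$ be the block $d_{(c-1)p+1}\cdots d_{cp}$, with its internal separators. For the indices of $v'$, counted from the right, use the blocks of the primed sequence in the same way. For every other $i$, take a new independent random word of length $p$. Put $D_p=|S|^{r+r'-2}$ if $s_p,\dots,s_{(r-1)p}$ and $s'_p,\dots,s'_{(r'-1)p}$ agree with the corresponding coefficients of $v$ and $v'$. Otherwise put $D_p=0$. Then $\EE D_p=1$, and weighting by $D_p$ amounts to conditioning on $D_p\neq0$.

Under this conditioning, and for $\ell,\ell'>Np$, we have $a=v(g^{(p)})h$ and $b=h'v'(g^{(p)})$. The remainders $h,h'$ have lengths $\ell-rp$ and $\ell'-r'p$. The laws of these lengths differ from the uniform law on $[\Lambda]$ by at most $Np/\Lambda=o(1)$ in total variation. Since $h^\ast th'^\ast=a^\ast(vtv')b^\ast$, the left side of \eqref{mix} equals
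\begin{equation}\label{mix2}
\EE\,F\Big(a,\ a^\ast\Big(\frac1P\sum_{p\in\mathcal P}D_p\,(vtv')(g^{(p)})\Big)b^\ast,\ b\Big)+o(1).
\end{equation}

The sets $\{p,2p,\dots,Np\}$ for $p\in\mathcal P$ are disjoint, and they lie one after another. Hence the $D_p$ are independent, and $P^{-1}\sum_pD_p\to1$ in $L^1$.

Next suppose that the letters involved are free. In each block $g_i^{(p)}$, mark the letter with the highest position. This letter occurs in no other block with parameter at most $p$. We may therefore replace each marked letter by its whole block, in decreasing order of $p$, and Lemma~\ref{L_free}(a) shows that freeness is preserved. So the entire family $(g_i^{(p)})_{i\in I,\,p\in\mathcal P}$ is free over $\Bb$. By Lemma~\ref{L_free}(c),
$$
\Big\|\frac1P\sum_{p\in\mathcal P}D_p\Big((vtv')(g^{(p)})-E_\Bb(vtv')\Big)\Big\|=\OO(P^{-1/2}).
$$
The exceptional event has probability $o(1)$, and the integrand in \eqref{mix2} is bounded uniformly in $P$. This proves \eqref{mix}.

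For the first formula in \eqref{mix1}, choose $i$ not occurring in $v'$. Apply \eqref{mix} to $F(a,x,b)=G(ax,b)$, with $v=g_i$ and with $g_i^\ast t$ in place of $t$. The second formula is symmetric.
\end{proof}

\section{An averaged matrix estimate}
\noindent
The next proposition bounds an average at matrix level $nk$ by the norm at level $k$, with no loss in the constant.

\begin{proposition}\label{P_core}
For all $n\in\mathbb N$ and $\delta>0$ there is $k\in\mathbb N$ with the following property. Put $I=[n]\times[k]$, and let $X\in\Ma_I(\QQ)$ be a unitary with $\n{X_{ij}}\leq2/\sqrt k$ for all $i,j$. Let $\theta\colon\QQ\to\LL(\Kk)$ and $\lambda_i,\rho_i\colon\QQ\to\Kk$ $(i\in I)$ be linear maps with
$$
\n{\theta^{(k)}}\leq1,\qquad\sum_i\n{\lambda_i}^2\leq1,\qquad\sum_i\n{\rho_i}^2\leq1.
$$
Then there is a probability measure $\mu$ on the unitary group of $\QQ$, supported on finitely many circles, such that
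$$
\Big|\sum_{i,j\in I}\iint\big\langle\theta(a^\ast X_{ij}b^\ast)\rho_j(b),\lambda_i(a^\ast)\big\rangle\,d\mu(a)\,d\mu(b)\Big|\leq1+\delta.
$$
\end{proposition}
\begin{proof}
Take integers $m\geq1$, $N>2m$ and $k>N$, to be chosen at the end. Constants in $\OO(\cdot)$ depend only on $n$ and $N$. Put $Y=X^\ast$, and choose a finite set $S$ of unitaries whose span contains the entries of $Y$. We use the construction of Section~3, with independent copies $h_\nu,h'_\nu$ $(\nu\in[n])$ of $h,h'$. The joint law is unchanged if any one of the $g_i$, $h_\nu$, $h'_\nu$ is multiplied by a scalar of modulus one. We call this {\it phase invariance}.

\step{Step 1: Two vectors and a matrix}
For a {\it path} $\bi=(i_1,\dots,i_r)\in I^r$, put
$$
g_\bi=g_{i_1}Y_{i_1i_2}g_{i_2}\cdots Y_{i_{r-1}i_r}g_{i_r},\qquad z_\bi=\prod_{c=1}^{r-1}E\big(Y_{i_ci_{c+1}}^\ast Y_{i_ci_{c+1}}\big)\in\ZZ_+.
$$
Since $Y$ is unitary and $E$ is tracial, the sum of $z_\bi$ over all paths with a given length and a given first index is $1$. The same holds for a given last index. Call a path {\it simple} if $r\leq N$ and its indices are distinct. For a simple path, $g_\bi$ is a monomial and
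\begin{equation}\label{gg}
E_\Bb(g_\bi g_\bi^\ast)=E_\Bb(g_\bi^\ast g_\bi)=z_\bi.
\end{equation}

Consider the unitary $U=\mathrm{diag}(g_i)\,Y$. For $t\geq1$, the $(i,i')$ entry of $U^tX$ is the sum of $g_\bl$ over all paths $\bl$ of length $t$ from $i$ to $i'$. Put
$$
q=\frac1m\sum_{c=0}^{m-1}U^c,\qquad y=(U^Nq^2X)^\ast=\sum_tf_t\,(U^tX)^\ast.
$$
Here $(f_t)$ is a probability vector supported in $\{N,\dots,N+2m-2\}$. Each such $t$ has at least $N-2m$ representations $t=r+s$ with $r,s\in[N]$. Hence
\begin{equation}\label{gamma}
\gamma\coloneqq\frac1N\sum_{r,s=1}^Nf_{r+s}\geq1-\frac{2m}N.
\end{equation}

Write $i=(\nu(i),\alpha(i))$ for $i\in I$. Define random vectors $L,R\in\Kk^k$ and a random matrix $\w y\in\Ma_k(\QQ)$ by
\begin{gather*}
L_\alpha=\frac1{\sqrt N}\sum_{\bi\colon\alpha(i_r)=\alpha}\lambda_{i_1}\big((g_\bi h_{\nu(i_r)})^\ast\big),\qquad
R_\beta=\frac1{\sqrt N}\sum_{\bj\colon\alpha(j_1)=\beta}\rho_{j_s}\big(h'_{\nu(j_1)}g_\bj\big),\\
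\w y_{\alpha\beta}=\sum_{\nu,\nu'\in[n]}h_\nu^\ast\,y_{(\nu,\alpha),(\nu',\beta)}\,h_{\nu'}'^\ast.
\end{gather*}
The first two sums run over all simple paths $\bi=(i_1,\dots,i_r)$ and $\bj=(j_1,\dots,j_s)$. We will estimate the number $\Gamma=\EE\ip{\theta^{(k)}(\w y)R,L}$ and then compute it.

\step{Step 2: Upper bound for $|\Gamma|$}
Expand $\EE\n{R}^2$ as a sum over pairs of simple paths $\bj,\bj'$. By phase invariance, only pairs with the same first index contribute. Let $j,j'$ be their last indices. Apply \eqref{mix1} with $G(x,b)=\ip{\rho_j(b),\rho_{j'}(x^\ast)}$, $v'=g_\bj$ and $t=g_{\bj'}^\ast$. We have $E_\Bb(g_{\bj'}^\ast g_\bj)=0$ for $\bj\neq\bj'$. So \eqref{gg} gives
$$
\EE\n{R}^2=\sum_j\int\ip{\rho_j(b),\rho_j(bc_j)}\,d\mu_P(b)+o(1),
$$
where $Nc_j$ is the sum of $z_\bj$ over the simple paths ending at $j$. Since $0\leq c_j\leq1$, we get $\EE\n{R}^2\leq1+o(1)$. In the same way, $\EE\n{L}^2\leq1+o(1)$.

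With probability $1-o(1)$, the family formed by all $g_i,h_\nu,h'_\nu$ is free over $\Bb$, by Lemma~\ref{L_free}(a). Suppose this is so. Write $y=y_1y_2$ with the contractions $y_1=(qX)^\ast$ and $y_2=(U^Nq)^\ast$. As $E_\Bb(U^c)=0$ for $c\neq0$, we have
$$
E(y_1y_1^\ast)=E(y_2^\ast y_2)=m^{-1}1.
$$
Regard $\Ma_I(\QQ)$ as $\Ma_n(\Ma_k(\QQ))$. Then $\w y=H^\ast y_1y_2H'^\ast$, where $H$ is the column $(h_\nu)$ and $H'$ is the row $(h'_\nu)$. For $\nu\neq\nu'$, the unitary $h_\nu h_{\nu'}^\ast$ is free over the algebra generated by $\Bb$ and the $g_i$. With $e_{\nu\nu'}$ denoting the matrix units of $\Ma_n$, Lemma~\ref{L_free}(b) yields
$$
\n{H^\ast y_1}^2\leq1+\sum_{\nu\neq\nu'}\n{y_1^\ast e_{\nu\nu'}h_\nu h_{\nu'}^\ast y_1}\leq1+2n^2m^{-1/2}.
$$
The same bound holds for $\n{y_2H'^\ast}^2$, and hence for $\n{\w y}$. Also, $\w y$, $L$ and $R$ are always bounded by a constant independent of $P$. By the Cauchy--Schwarz inequality,
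\begin{equation}\label{upper}
|\Gamma|\leq1+2n^2m^{-1/2}+o(1).
\end{equation}

\step{Step 3: Computing $\Gamma$}
Put $F_{ij}(a,x,b)=\ip{\theta(x)\rho_j(b),\lambda_i(a^\ast)}$. This trilinear form has norm at most $\n{\lambda_i}\n{\rho_j}$, and
\begin{equation}\label{sums}
\sum_{i,j}\n{\lambda_i}\n{\rho_j}\leq nk,\qquad\sum_i\n{\lambda_i}\n{\rho_i}\leq1.
\end{equation}
Expanding $\Gamma$ and using phase invariance, we obtain
\begin{equation}\label{expand}
\Gamma=\frac1N\sum_{\bi,\bj}f_{r+s}\sum_\bl\EE\,F_{ij}\big(g_\bi h,\ h^\ast g_\bl^\ast h'^\ast,\ h'g_\bj\big).
\end{equation}
Here $\bi,\bj$ are simple paths of lengths $r,s$, and $i=i_1$, $j=j_s$. The path $\bl$ runs over those rearrangements of the concatenation $\bj\bi$ which start at $j_1$ and end at $i_r$. There are at most $(2N)!$ of them.

First consider the pairs $\bi,\bj$ with a common index. Each term in \eqref{expand} involves $2(r+s)-3$ entries of $Y$, so it is $\OO(k^{3/2-r-s})\n{\lambda_i}\n{\rho_j}$. For fixed $r,s,i,j$, the number of such pairs is $\OO(k^{r+s-3})$ if $i\neq j$, and $\OO(k^{r+s-2})$ if $i=j$. By \eqref{sums}, their total contribution is $\OO(k^{-1/2})$.

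To the remaining pairs we apply \eqref{mix}. If $\bl\neq\bj\bi$, then the free group element underlying $g_\bi g_\bl^\ast g_\bj$ is nontrivial, so $E_\Bb$ annihilates this word. If $\bl=\bj\bi$, then $g_\bl^\ast=g_\bi^\ast X_{ij}g_\bj^\ast$. Since $\bi$ and $\bj$ are disjoint, \eqref{gg} gives
$$
E_\Bb(g_\bi g_\bl^\ast g_\bj)=z_\bi z_\bj X_{ij}.
$$

Fix $r,s,i,j$. The sum of $z_\bi z_\bj$ over all pairs of paths with these lengths and endpoints is $1$, and each summand has norm $\OO(k^{2-r-s})$. If $i\neq j$, only $\OO(k^{r+s-3})$ pairs have a repeated index. So the sum over disjoint simple pairs is $1+\OO(k^{-1})$ in norm. If $i=j$, that sum is empty. Using $\n{X_{ij}}\leq2/\sqrt k$ and \eqref{sums} once more, we conclude that
$$
\Gamma=\gamma\sum_{i,j}F_{ij}^\sharp(X_{ij})+\OO(k^{-1/2})+o(1).
$$
Compare this with \eqref{gamma} and \eqref{upper}. Choose $m$, then $N$, then $k$ large in terms of $n$ and $\delta$. Finally choose $P$ large and put $\mu=\mu_P$.
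\end{proof}

\section{Approximation by complete contractions}
\noindent
For a linear map $\psi$ into $\LL(\Hh)$, write $\n{\psi}_\kappa=\sup_{\n{x}\leq1}\n{\kappa\psi(x)\kappa}$. Suppose that the domain is unital and \eqref{triple} holds. If $a,b$ are random elements with $aa^\ast=b^\ast b=1$, then the map
\begin{equation}\label{average}
\psi(x)=\EE\,\phi_1(a)\phi_2(a^\ast xb^\ast)\phi_3(b)
\end{equation}
satisfies $\n{\psi-\chi}_\kappa\leq\e$.

\begin{lemma}\label{L_local}
Let $\MM$ be a von Neumann algebra which is properly infinite, finite of type~$\mathrm I$, or of type~$\mathrm{II}_1$. Let $\phi_1,\phi_2,\phi_3,\chi$ be normal maps on $\MM$ satisfying the hypotheses of Theorem~{\rm C}. Given a unitary $X\in\Ma_n(\MM)$, vectors $\xi,\eta\in\Hh^n$ and $\delta>0$, put
$$
l^2=\sum_\nu\sup_{\n{a}\leq1}\n{\phi_1(a)^\ast\eta_\nu}^2,\qquad r^2=\sum_\nu\sup_{\n{b}\leq1}\n{\phi_3(b)\xi_\nu}^2.
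$$
Then there is a linear map $\psi\colon\MM\to\LL(\Hh)$ with
$$
\n{\psi-\chi}_\kappa\leq\e\qquad\text{and}\qquad|\ip{\psi^{(n)}(X)\xi,\eta}|\leq lr+\delta.
$$
\end{lemma}
\begin{proof}
{\it Case 1: $\MM$ is properly infinite.} Take isometries $v_c$ $(c\in\mathbb Z/n\mathbb Z)$ with orthogonal ranges. Use \eqref{average} with $a=v_c^\ast$ and $b=v_{c'}$, where $c,c'$ are independent and uniform. With independent random signs $\sigma_\nu,\sigma'_\nu$, the number $\ip{\psi^{(n)}(X)\xi,\eta}$ equals
$$
\EE\Big\langle\phi_2\Big(\sum_{\nu,\nu'}\sigma_\nu\sigma'_{\nu'}v_{c+\nu}X_{\nu\nu'}v_{c'+\nu'}^\ast\Big)\sum_\nu\sigma'_\nu\phi_3(v_{c'+\nu})\xi_\nu,\ \sum_\nu\sigma_\nu\phi_1(v_{c+\nu}^\ast)^\ast\eta_\nu\Big\rangle.
$$
The argument of $\phi_2$ is a contraction, so the modulus is at most $lr$.

\smallskip
In the two finite cases we make some reductions. The normal functionals $\ip{\chi(\cdot)\xi_{\nu'},\eta_\nu}$ are supported on a central summand which has a faithful normal tracial state. We put $\psi=\chi$ on the complementary summand, so we may assume that $\MM$ has such a state. Let $\MM_0\subseteq\MM$ be a von Neumann subalgebra with trace-preserving expectation $E_0$. A map $\psi_0$ on $\MM_0$ extends to $\psi=\psi_0E_0+\chi(\mathrm{id}-E_0)$, and this does not increase its distance from $\chi$ in $\n{\cdot}_\kappa$.

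\smallskip
{\it Case 2: $\MM$ is finite of type~$\mathrm I$.} Choose $\MM_0$ finite-dimensional and such that $|\ip{\chi^{(n)}(X-E_0^{(n)}(X))\xi,\eta}|\leq\delta$. Define $\psi_0$ by \eqref{average}, with $b=1$ and with $a$ Haar distributed in the unitary group of $\MM_0$. The linear maps $f\colon\MM_0\to\Hh$ form a Hilbert space under the norm $(\EE\n{f(a)}^2)^{1/2}$. The formula $(\pi(x)f)(a)=f(ax)$ defines a $^\ast$-representation on it. We have $\ip{\psi_0(x)\xi_{\nu'},\eta_\nu}=\ip{\pi(x)f_{\nu'},f'_\nu}$, where
$$
f_\nu(a)=\phi_2(a)\phi_3(1)\xi_\nu,\qquad f'_\nu(a)=\phi_1(a^\ast)^\ast\eta_\nu.
$$
Hence $|\ip{\psi_0^{(n)}(E_0^{(n)}(X))\xi,\eta}|\leq lr$.

\smallskip
{\it Case 3: $\MM$ is of type~$\mathrm{II}_1$.} Passing to the subalgebra generated by the entries of $X$ and a unital hyperfinite subfactor, we may assume that $\MM$ has separable predual.

We first extend the maps to $\MM^\omega=\ell^\infty(\MM)/\mathcal J$. Each of the four maps, applied coordinatewise, gives a map from $\ell^\infty(\MM)$ into the operators on the Hilbert space ultrapower $\Hh^\omega$. Extend it normally to $\ell^\infty(\MM)^{\ast\ast}=\mathcal J^{\ast\ast}\oplus(\MM^\omega)^{\ast\ast}$, and restrict it to the copy of $\MM^\omega$ in the second summand. The resulting maps $\w\phi_i,\w\chi$ satisfy the hypotheses of Theorem~C, with the ultrapower of $\kappa$ as weight. The numbers $l$ and $r$ do not increase.

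For $\zeta,\zeta'\in\Hh$, the functional $(x_c)\mapsto\lim_\omega\ip{\chi(x_c)\zeta,\zeta'}$ vanishes on $\mathcal J$, because $\chi$ is normal. So for $x\in\MM$, the compression of $\w\chi(x)$ to $\Hh$ is $\chi(x)$. Moreover, $\Hh$ reduces the weight. It therefore suffices to find a suitable average \eqref{average} for the $\w\phi_i$, with unitaries $a,b\in\MM^\omega$, and to compress it to $\Hh$.

Take $k$ from Proposition~\ref{P_core}. Write $\MM^\omega=\Ma_k\otimes\QQ$, where $\QQ$ is again an ultrapower as in Theorem~\ref{T_popa}, and let $e_{\alpha\beta}$ be the matrix units of $\Ma_k$. Choose a unitary $w\in\MM^\omega$ free over a coefficient algebra containing $\Ma_k$ and the entries of $X$. Regard $X'=(wX_{\nu\nu'})$ as a unitary in $\Ma_I(\QQ)$. By Lemma~\ref{L_free}(b), its entries have norms $\n{e_{1\alpha}wX_{\nu\nu'}e_{\beta1}}\leq2/\sqrt k$. With $\Kk=(\Hh^\omega)^k$, define maps on $\QQ$ by
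\begin{gather*}
\theta(x)=k^{-1}\big(\w\phi_2(e_{\alpha'\beta'}x)\big)_{\alpha',\beta'},\\
\lambda_{(\nu,\alpha)}(x)=k^{-1/2}\big(\w\phi_1(w^\ast e_{\alpha\alpha'}x^\ast)^\ast\eta_\nu\big)_{\alpha'},\qquad
\rho_{(\nu,\beta)}(x)=k^{-1/2}\big(\w\phi_3(e_{\beta'\beta}x)\xi_\nu\big)_{\beta'}.
\end{gather*}

Let $V,V'$ be independent Haar unitaries in $\Ma_k$. Their entries are orthogonal random variables of variance $1/k$. Thus, for contractions $x_\beta\in\QQ$,
$$
\sum_\beta\n{\rho_{(\nu,\beta)}(x_\beta)}^2=\EE\n{\w\phi_3(V\mathrm{diag}(x_\beta))\xi_\nu}^2.
$$
So $\sum_i\n{\rho_i}^2\leq r^2$, and similarly $\sum_i\n{\lambda_i}^2\leq l^2$. For $x\in\Ma_k(\QQ)=\MM^\omega$ and $\zeta,\zeta'\in\Kk^k$, the same orthogonality gives
$$
\ip{\theta^{(k)}(x)\zeta,\zeta'}=k\,\EE\Big\langle\w\phi_2(VxV'^\ast)\sum_{\beta,\beta'}V'_{\beta'\beta}\zeta_{\beta\beta'},\ \sum_{\alpha,\alpha'}V_{\alpha'\alpha}\zeta'_{\alpha\alpha'}\Big\rangle.
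$$
Hence $\n{\theta^{(k)}}\leq1$.

Let $\mu$ be given by Proposition~\ref{P_core}, after normalizing $\lambda_i$ and $\rho_i$. Let $a_0,b_0$ have law $\mu$, with $a_0,b_0,V,V'$ independent, and put $a=w^\ast Va_0$ and $b=b_0V'$. Since $\EE\,V\otimes V^\ast=k^{-1}\sum e_{\alpha\alpha'}\otimes e_{\alpha'\alpha}$, the corresponding average satisfies
$$
\ip{\psi^{(n)}(X)\xi,\eta}=\sum_{i,j\in I}\EE\big\langle\theta(a_0^\ast X'_{ij}b_0^\ast)\rho_j(b_0),\lambda_i(a_0^\ast)\big\rangle.
$$
This has modulus at most $(1+\delta)lr$, which suffices because $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem {\rm C}]
Extend the maps normally to $\Aa^{\ast\ast}$, which is a direct sum of three algebras of the kinds in Lemma~\ref{L_local}. Let $X\in\Ma_n(\Aa)$ be a contraction, let $\xi,\eta\in\Hh^n$ be unit vectors, and let $\delta>0$. We claim that there is a linear map $\psi$ with
\begin{equation}\label{local}
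\n{\psi-\chi}_\kappa\leq3\e,\qquad|\ip{\psi^{(n)}(X)\xi,\eta}|\leq1+3\delta.
\end{equation}
Dilate $X$ to a unitary in $\Ma_{2n}(\Aa^{\ast\ast})$ and extend $\xi,\eta$ by zeros. Apply Lemma~\ref{L_local} to each summand, with constants $l_c,r_c$ $(c=1,2,3)$, and add the three maps. For contractions $b_c$ in the three summands and independent random signs,
$$
\sum_c\n{\phi_3(b_c)\xi_\nu}^2=\EE\Big\|\phi_3\Big(\sum_c\pm b_c\Big)\xi_\nu\Big\|^2\leq\n{\xi_\nu}^2.
$$
So $\sum r_c^2\leq1$, and likewise $\sum l_c^2\leq1$. Thus $\sum l_cr_c\leq1$, which proves \eqref{local}.

Let $\mathsf C$ be the set of complete contractions $\Aa\to\LL(\Hh)$, and let $\mathsf D$ be the set of linear maps $\psi$ with $\n{\psi-\chi}_\kappa\leq3\e$. Both sets are convex and compact in the pointwise weak operator topology. Suppose they are disjoint. Then some $t\in\Aa\otimes\Hh\otimes\overline\Hh$ satisfies
$$
\sup_{\psi\in\mathsf C}|t(\psi)|<1<\inf_{\psi\in\mathsf D}\mathrm{Re}\,t(\psi).
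$$
Let $|t|$ be the infimum of $\n{X}\n{\xi}\n{\eta}$ over all representations $t(\psi)=\ip{\psi^{(n)}(X)\xi,\eta}$. Taking direct sums shows that $|\cdot|$ is a seminorm. The linear functionals dominated by it are exactly the members of $\mathsf C$. By the Hahn--Banach theorem, $|t|<1$. This contradicts \eqref{local} for small $\delta$.
\end{proof}

We will also need the following commutator estimate. Apart from the constant and the algebra $\mathcal R$, it is the one proved in \cite{OAIsim}.

\begin{corollary}\label{C_comm}
Let $\mathcal R\subseteq\LL(\Kk)$ be an injective von Neumann algebra and $\Cc\subseteq\mathcal R'$ a unital \cs-algebra. If $T=T^\ast\in\mathcal R'$ satisfies $\n{[T,x]}\leq\gamma\n{x}$ for all $x\in\Cc$, then there is a self-adjoint $T'\in\Cc'\cap\mathcal R'$ with $\n{T-T'}\leq4\gamma$.
\end{corollary}
\begin{proof}
We may assume $\gamma>0$. The homomorphism $u(x)=\left(\begin{smallmatrix}x&[T,x]/2\gamma\\0&x\end{smallmatrix}\right)$ has norm at most $3/2$. Theorem~C with $\e=0$, $\phi_i=\frac23u$ and $\chi=\frac8{27}u$ shows that $[T,\cdot\,]$ has completely bounded norm at most $27\gamma/4$. By Theorem~\ref{T_chr}, some element of $\Cc'$ lies within $4\gamma$ of $T$. Apply property~P of $\mathcal R$ to this element and take the real part.
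\end{proof}

\section{Dilating approximate Jordan maps}
\noindent
Let $\NN\subseteq\LL(\Hh)$ be injective, and let $\kappa\in\NN$ with $\kappa\geq1$. For $a\in\LL(\Hh)$ put
$$
\n{a}_\kappa=\n{\kappa a\kappa},\qquad\nn{a}=\max\{\n{a},\n{\kappa a\kappa^{-1}},\n{\kappa^{-1}a\kappa}\}.
$$
Both norms are invariant under the involution, and the second is submultiplicative. Moreover,
\begin{equation}\label{ideal}
\nn{a}\leq\n{a}_\kappa,\qquad\max\{\n{ab}_\kappa,\n{ba}_\kappa\}\leq\nn{a}\,\n{b}_\kappa.
\end{equation}
Throughout this section, $\MM$ is a von Neumann algebra and $\theta\colon\MM\to\NN$ is a self-adjoint linear map such that, for all contractions $x,y$,
\begin{equation}\label{jordan}
\nn{\theta(x)}\leq c,\quad\n{\theta(1)-1}_\kappa\leq c,\quad\n{\theta(x)\theta(y)+\theta(y)\theta(x)-\theta(xy+yx)}_\kappa\leq c.
\end{equation}
The letter $C$ denotes constants depending only on $c$. We write $a\equiv b$ if $\n{a-b}_\kappa\leq C$, where any variables from $\MM$ are understood to be contractions. By \eqref{ideal}, congruences may be multiplied by elements with $\nn{\cdot}\leq C$.

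Let $z\in\MM$ be the largest central projection for which $z\MM$ is abelian. The algebra $(1-z)\MM$ contains a unital copy of $\Ma_2\oplus\Ma_3$, where either block is allowed to be zero. Indeed, every integer $n\geq2$ is a sum of twos and threes, and in the summands not of finite type~I the unit can be halved. Let $q_1,q_2$ and $q_3,q_4,q_5$ be the diagonal matrix units of the two blocks. For each $i$, choose a matrix unit $e_i\in q_i\MM q_{i'}$, with $i'\neq i$ in the same block. Put
\begin{equation}\label{p}
p=\theta(z)+\sum_{i=1}^5p_i,\qquad p_i=\theta(q_i)\theta(e_i)\theta(e_i^\ast)\theta(q_i).
\end{equation}
Then $p=p^\ast\in\NN$ and $\nn{p}\leq C$.

\begin{lemma}\label{L_split}
We have $p^2\equiv p$, $p\theta(x)\equiv\theta(x)p$, and
$$
p\theta(xy)\equiv p\theta(x)\theta(y),\qquad(1-p)\theta(xy)\equiv(1-p)\theta(y)\theta(x).
$$
\end{lemma}
\begin{proof}
Positive contractions in $\MM$ are norm limits of convex combinations of projections. So it suffices to treat projections $x,y$.

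First suppose that $\theta$ is an exact unital Jordan homomorphism into a complex algebra. We show that the four relations are then equalities. The map $\theta$ sends orthogonal projections to orthogonal idempotents, and $\theta(gxg)=\theta(g)\theta(x)\theta(g)$. In particular, $\theta(zx)\theta(zy)=\theta(zxy)$ for projections $x,y$, which settles the summand $z\MM$.

Call a projection $g$ {\it admissible} if $g=q_3+q_4+q_5$, or if $g=q_1+q_2+q_i+q_j$ with $3\leq i<j\leq5$. Then $g\MM g$ is a $3\times3$ or $2\times2$ matrix ring, and Theorem~\ref{T_JR} gives a splitting idempotent $p_g$ for it. If $e\in q_i\MM q_{i'}$ is an off-diagonal matrix unit lying in $g\MM g$, then
$$
\theta(q_i)\theta(e)\theta(e^\ast)\theta(q_i)=p_g\theta(q_i),
$$
since $q_iee^\ast q_i=q_i$ and $q_ie^\ast eq_i=0$. Taking $g=q_3+q_4+q_5$, we see that $p_i$ does not depend on the choice of $i'$. Hence $p^2=p$, and $p\theta(g)=\theta(g)p=p_g$ for every admissible $g$.

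Each space $q_i\MM q_j$ lies in an admissible corner. Two such spaces either lie in a common admissible corner, or have disjoint index sets. In the latter case all the products concerned vanish. The equalities follow by bilinearity.

Now suppose that the lemma fails for some $c$. Take a sequence of data $(\MM_j,\theta_j,\kappa_j)$ and projections $x_j,y_j$ for which one of the four errors tends to infinity in $\n{\cdot}_{\kappa_j}$. The sequences of operators bounded in $\nn{\cdot}$ form an algebra. By \eqref{ideal}, those bounded in $\n{\cdot}_{\kappa_j}$ form an ideal of it. By \eqref{jordan}, the $\theta_j$ induce an exact unital Jordan homomorphism from $\prod_j\MM_j$ into the quotient. The first part of the proof shows that the sequence of errors belongs to the ideal, a contradiction.
\end{proof}

\begin{proposition}\label{P_dil}
There are a unital Jordan $^\ast$-homomorphism $J\colon\MM\to\LL(\Kk)$, an isometry $W\colon\Hh\to\Kk$ and a normal unital representation $\varrho$ of $\NN'$ on $\Kk$ such that:
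\begin{itemize}
\item[{\rm (i)}] $\varrho(\NN')$ commutes with $J(\MM)$, and $\varrho(b)W=Wb$ for $b\in\NN'$;
\item[{\rm (ii)}] $W^\ast J(x)W\equiv\theta(x)$ and $\n{(J(x)W-W\theta(x))\kappa}\leq C\n{x}$;
\item[{\rm (iii)}] if $T=T^\ast\in\varrho(\NN')'$ and $\n{[T,J(x)]}\leq\gamma\n{x}$ for all $x\in\MM$, then $T$ is within $C\gamma$ of a self-adjoint operator commuting with $J(\MM)$ and $\varrho(\NN')$.
\end{itemize}
If in addition $\n{\theta(x)\theta(y)-\theta(xy)}_\kappa\leq c$ for all contractions $x,y$, then $J$ can be chosen multiplicative.
\end{proposition}
\begin{proof}
Put $\theta_+=p\theta(\cdot)p$ and $\theta_-=(1-p)\theta(\cdot)(1-p)$. Under the additional assumption, use $1$ in place of $p$. By Lemma~\ref{L_split}, $\theta\equiv\theta_++\theta_-$. Modulo $\equiv$, the map $\theta_+$ is multiplicative and $\theta_-$ is antimultiplicative.

For a unitary $u$ we have $\theta_+(u)^\ast\theta_+(u)\equiv p\equiv1-(1-p)^2$. Hence $\theta_+(u)^\ast\theta_+(u)\leq1+C\kappa^{-2}$. Put $r=(1+C\kappa^{-2})^{-1/2}$, so that $r\equiv1$. By the Russo--Dye theorem, $\theta_+(\cdot)r$ is a contraction. Apply Theorem~C with $\phi_i=\theta_+(\cdot)r$ and $\chi=\theta_+$. We obtain a complete contraction $\Psi$ with $\Psi(x)\equiv\theta_+(x)$.

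Write $\Psi=V_1^\ast\pi(\cdot)V_2$, with a unital $^\ast$-representation $\pi$ and contractions $V_1,V_2$. Put $W_\pm=\frac12(V_1\pm V_2)p$. Then
\begin{gather*}
W_+^\ast\pi(x)W_+-W_-^\ast\pi(x)W_-=\tfrac12p\big(\Psi(x)+\Psi(x^\ast)^\ast\big)p\equiv\theta_+(x),\\
0\leq4W_-^\ast W_-\leq2p^2-p\big(\Psi(1)+\Psi(1)^\ast\big)p\equiv0.
\end{gather*}
The second line gives $\n{W_-\kappa}\leq C$. So the completely positive map $\psi_+=W_+^\ast\pi(\cdot)W_+$ satisfies $\psi_+(x)\equiv\theta_+(x)$. In the same way we get $\psi_-$, completely positive on $\MM^{\mathrm{op}}$, with $\psi_-(x)\equiv\theta_-(x)$. In the multiplicative case we take $\psi_-=0$.

We make three modifications, each of which preserves these congruences. First, compose $\psi_\pm$ with a conditional expectation onto $\NN$; this is allowed because $\kappa\in\NN$. Second, since $\psi_+(1)+\psi_-(1)\equiv1$, we can multiply both maps on both sides by an operator of the same form as $r$ to get $\psi_+(1)+\psi_-(1)\leq1$. Third, add $f(\cdot)(1-\psi_+(1)-\psi_-(1))$ to $\psi_+$, where $f$ is a state. Now $\psi_++\psi_-$ is unital.

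Let $(J,W)$ be the direct sum of the minimal Stinespring dilations of $\psi_+$ and $\psi_-$, acting on $\Kk=\Kk_+\oplus\Kk_-$. Then $J$ is a $^\ast$-homomorphism on $\Kk_+$ and a $^\ast$-antihomomorphism on $\Kk_-$. Arveson's commutant lifting on each summand gives $\varrho$ and (i). The first part of (ii) holds by construction. For a self-adjoint unitary $s$, put $D=J(s)W-W\theta(s)$. Then
$$
D^\ast D=1-\theta(s)W^\ast J(s)W-W^\ast J(s)W\theta(s)+\theta(s)^2\equiv1-\theta(s)^2\equiv0.
$$
So $\n{D\kappa}\leq C$. Self-adjoint contractions are limits of convex combinations of such $s$, and (ii) follows.

For (iii), let $P_\pm$ be the projections onto $\Kk_\pm$, and put $Q_\pm=P_\pm J(1-z)$. We have
$$
Q_+=\sum_iJ(q_i)J(e_i)J(e_i^\ast)J(q_i),\qquad Q_-=J(1-z)-Q_+.
$$
Thus $\n{[T,Q_\pm]}\leq C\gamma$. The \cs-algebra $\Cc=J(z\MM)\oplus Q_+J(\MM)\oplus Q_-J(\MM)$ contains $J(\MM)$ and commutes with $\varrho(\NN')$. Each of its contractions has the form $J(x_0)+Q_+J(x_1)+Q_-J(x_2)$, with contractions $x_i$. So Corollary~\ref{C_comm} applies to $\Cc$ and $\mathcal R=\varrho(\NN')$.
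\end{proof}

\section{Passing from dilations to exact maps}
\noindent
In this section, all constants $C$ are absolute. We may assume that $\e>0$.

\begin{proof}[Proof of Theorem {\rm A}]
Let $m$ be the supremum of $\n{\phi(x)}$ over self-adjoint contractions $x$. In both (a) and (b) we have $m^2\leq(1+\e)m+\e$, so $\n{\phi}\leq2m\leq2+4\e$. If $\e$ exceeds a fixed positive constant, the zero map is therefore a good enough approximant. So let $\e$ be small. Replacing $\phi(x)$ by $\frac12(\phi(x)+\phi(x^\ast)^\ast)$ and $\e$ by $C\e$, we may assume that $\phi$ is self-adjoint.

Adjoin a new unit to $\Aa$, send it to $1\in\NN$, and extend the resulting map normally to the second dual $\MM$. By polarization, this extension $\theta$ satisfies \eqref{jordan} with $\kappa=\e^{-1/2}1$ and an absolute constant $c$. In case (a) it also satisfies the additional assumption of Proposition~\ref{P_dil}. That proposition gives
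$$
\n{W^\ast J(x)W-\theta(x)}\leq C\e\n{x},\qquad\n{J(x)W-W\theta(x)}\leq C\sqrt\e\,\n{x}.
$$

Hence $P=WW^\ast\in\varrho(\NN')'$ satisfies $\n{[P,J(x)]}\leq C\sqrt\e\,\n{x}$. By (iii) and functional calculus, there is a projection $Q$ commuting with $J(\MM)$ and $\varrho(\NN')$ such that $\n{P-Q}\leq C\sqrt\e<1$. Put $d=W^\ast QW$. Then
$$
\n{1-d}=\n{(1-Q)W}^2\leq C\e.
$$
The operator $v=QWd^{-1/2}$ is an isometry onto $Q\Kk$, and $\varrho(b)v=vb$ for $b\in\NN'$. So $J_0=v^\ast J(\cdot)v$ is a Jordan $^\ast$-homomorphism into $\NN''=\NN$, and it is multiplicative in case (a). Finally,
$$
W^\ast J(x)W=d^{1/2}J_0(x)d^{1/2}+W^\ast(1-Q)J(x)(1-Q)W,
$$
which is within $C\e\n{x}$ of $J_0(x)$. It remains to restrict $J_0$ to $\Aa$.
\end{proof}

For Theorem~B we use two results of Kochanek \cite[Lemma~3.1 and Prop.~3.2]{K}. First, a self-adjoint $\e$-order zero map from a nonunital \cs-algebra into $\NN$ extends to such a map from the unitization into $\NN$. Second, an $\e$-order zero map on a unital \cs-algebra satisfies
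\begin{equation}\label{koch}
\n{\phi(x)^2-\phi(1)\phi(x^2)}\leq108\e\n{x}^2\quad\text{for all }x.
\end{equation}

\begin{proof}[Proof of Theorem {\rm B}]
We may assume that $\Aa$ is unital. Dividing $\phi$ by $\sqrt\e$, we may also assume that $\e=1$. Write $\OO(1)$ for an operator whose norm is bounded by an absolute constant when the variables $x,y$ are contractions. We must find a disjointness preserving $\Phi$ with $\Phi(x)=\phi(x)+\OO(1)$.

\step{Step 1: Normalization}
Put $h=\phi(1)$. Apply \eqref{koch} to square roots of positive elements and take adjoints. Also, polarize \eqref{koch}. This gives
\begin{equation}\label{basic}
[h,\phi(x)]=\OO(1),\qquad\phi(x)\phi(y)+\phi(y)\phi(x)=h\phi(xy+yx)+\OO(1).
\end{equation}
Both relations pass to the normal extension of $\phi$ to $\MM=\Aa^{\ast\ast}$.

Let $\kappa=(1+h^2)^{1/2}$, and let $\sigma$ be the sign of $h$, taken to be $1$ on $\ker h$. For a self-adjoint unitary $s$ we have $\phi(s)^2=h^2+\OO(1)\leq C\kappa^2$. Consequently, $\phi(x)\kappa^{-1}$ and $\kappa^{-1}\phi(x)$ are $\OO(1)$. Since $0\leq\kappa-|h|\leq\kappa^{-1}$, it follows that
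\begin{equation}\label{sign}
\kappa\sigma\phi(x)=h\phi(x)+\OO(1)=\phi(x)\sigma\kappa+\OO(1).
\end{equation}
Define $\theta(x)=\frac12\kappa^{-1}(h\phi(x)+\phi(x)h)\kappa^{-1}$. In the notation of Section~6, \eqref{sign} says that
$$
\theta(x)\equiv\sigma\phi(x)\kappa^{-1}\equiv\kappa^{-1}\phi(x)\sigma.
$$
These two expressions show that $\nn{\theta(x)}\leq C$, and that $\theta(x)\theta(y)\equiv\kappa^{-1}\phi(x)\phi(y)\kappa^{-1}$. Also $\theta(1)=1-\kappa^{-2}$. By \eqref{basic}, the map $\theta$ satisfies \eqref{jordan} with an absolute constant.

Let $x'$ be either off-diagonal corner of $\phi(x)$ with respect to $\sigma$. By \eqref{sign}, $\kappa x'+x'\kappa=\OO(1)$. As $\kappa\geq1$, we get
$$
x'=\int_0^\infty e^{-t\kappa}(\kappa x'+x'\kappa)e^{-t\kappa}\,dt=\OO(1).
$$
Therefore
\begin{equation}\label{thetah}
\theta(x)h=\sigma\phi(x)\kappa^{-1}h+\OO(1)=\sigma\phi(x)\sigma+\OO(1)=\phi(x)+\OO(1).
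\end{equation}

\step{Step 2: Moving the weight into the commutant}
Take $J,W,\varrho$ from Proposition~\ref{P_dil}. Since $\n{\kappa^{-1}h}\leq1$, assertion (ii) and \eqref{thetah} give $J(x)Wh=W\phi(x)+\OO(1)$. Thus $T=WhW^\ast\in\varrho(\NN')'$ satisfies
$$
J(x)T=W\phi(x)W^\ast+\OO(1).
$$
Taking adjoints, we find that $[T,J(x)]=\OO(1)$. By (iii), there is a self-adjoint $T'$ commuting with $J(\MM)$ and $\varrho(\NN')$ such that $\n{T-T'}\leq C_1$, where $C_1>0$ is absolute. Let $e$ be the spectral projection of $|T'|$ for $(2C_1,\infty)$. Then
\begin{equation}\label{almost}
\phi(x)=W^\ast eJ(x)T'eW+\OO(1).
\end{equation}

\step{Step 3: Returning to $\Hh$}
Put $P=WW^\ast$. Since $(1-P)T=0$, we have $\n{(1-P)T'}\leq C_1$, and hence $\n{(1-P)e}\leq\frac12$. So $d=ePe$ is invertible on $e\Kk$, and $v=W^\ast ed^{-1/2}$ is a partial isometry with $v^\ast v=e$. Define
$$
\Phi(x)=vJ(x)T'v^\ast.
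$$
This map is self-adjoint. Its values commute with $\NN'$, so they lie in $\NN$. Moreover, $\Phi(x)\Phi(y)=vJ(x)J(y)T'^2v^\ast$, which vanishes for orthogonal positive $x,y$. Thus $\Phi$ is disjointness preserving.

Finally, $W^\ast e=vd^{1/2}$ and $(e-d^{1/2})^2\leq(e-d)^2$. So
$$
\n{(W^\ast e-v)T'}\leq\n{(e-d)T'}=\n{e(1-P)T'e}\leq C_1.
$$
Since $T'$ commutes with $J(x)$, we may replace $W^\ast e$ by $v$, and then $eW$ by $v^\ast$, in \eqref{almost}. Each replacement costs $\OO(1)$. Hence $\phi(x)=\Phi(x)+\OO(1)$.
\end{proof}

\section{Examples}
\noindent
The orders of approximation in Theorems A and B cannot be improved. For Theorem~A, consider $\lambda\mapsto(1+\e)\lambda$ on $\C$. For Theorem~B, the map $\C^2\ni(s,t)\mapsto\sqrt\e\,(s+t)\in\C$ is $\e$-order zero. Every disjointness preserving map $\C^2\to\C$ vanishes on one of the coordinates, so it lies at distance at least $\sqrt\e$ from this map.

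Both theorems apply to $\mathrm C^\ast(\mathbb F_2)$, $\mathrm C^\ast_r(\mathbb F_2)$ and the free group factors, on Hilbert spaces of any dimension. By contrast, the group $\mathbb F_2$ has uniformly approximate unitary representations which are far from all representations (see \cite{BOT}).

The results also extend to maps which are only approximately self-adjoint, with values in a \cs-algebra.

\begin{corollary}
Let $\Aa$ and $\Bb\subseteq\LL(\Hh)$ be \cs-algebras, and let $\phi\colon\Aa\to\Bb$ be $\e$-disjointness preserving. Then there is a disjointness preserving map $\Phi\colon\Aa\to\LL(\Hh)$ with
$$
\n{\phi-\Phi}\leq K\sqrt{\e(1+\n{\phi})}+\e/2.
$$
If $\Bb$ is nuclear, $\Phi$ can be chosen with values in $\Bb''$.
\end{corollary}
\begin{proof}
By \cite[Lemma~2.3]{K}, the map $\phi$ lies within $\e/2$ of a self-adjoint $(\e+\frac12\e\n{\phi})$-order zero map into $\Bb$. Apply Theorem~B with $\NN=\LL(\Hh)$. If $\Bb$ is nuclear, then $\Bb''$ is injective and we take $\NN=\Bb''$ instead.
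\end{proof}

\begin{remark}
Linearity and approximate self-adjointness are both used in the proof of Theorem~A. We do not settle the nonlinear version of \cite{MV} for nonnuclear domains, nor the version for bounded almost multiplicative maps with no condition on the involution.
\end{remark}

\end{document}
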